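\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newcommand{\FF}{\vspace*{\medskipamount}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\qed}{\hfill $\square$ \smallbreak}
\newenvironment{proof}{\noindent{\bf Proof:}}{\qed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Deterministic Consensus with Crashes\\ in $t+1$ Rounds and Linear Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study deterministic consensus in a synchronous complete network of $n$ nodes, up to $t$ of which may crash.
The problem requires $\Omega(n)$ messages and, for $t\le n-2$, it requires $t+1$ rounds.
We show that one algorithm meets both bounds: for every $t<n$, it takes exactly $t+1$ rounds and sends $\cO(n)$ messages.
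The best previous bound for $t+1$ rounds was $\cO(nt)$ messages, and linear time with linear communication was known only for $t=\cO(\frac{n}{\log n})$.
For binary inputs, and still in $t+1$ rounds, $\cO(n)$ bits suffice if $t\le(1-\varepsilon)n$ for a fixed $\varepsilon>0$, and $\cO(n\log^2 n)$ bits suffice for every $t<n$.
A variant sends $\cO(n\log n)$ messages and decides by round $\min\{t+1,f+\cO(1)\}$ when $f$ crashes occur.
In contrast, deciding by round $f+1$ is known to require $\Omega(n^2f)$ messages.

\FF

\noindent
\textbf{Keywords:} crash failure, consensus, round complexity, message complexity, early deciding, pointer jumping
\end{abstract}

\section{Introduction}
\label{sec:introduction}

This paper is about the cost of deterministic consensus among $n$ synchronous nodes, at most $t$ of which may crash.
Time and communication are each well understood in isolation.
Every algorithm needs $t+1$ rounds when $t\le n-2$~\cite{AguileraT99,DolevS83}, and every algorithm needs $\Omega(n)$ messages~\cite{AmdurWH92}.
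The first bound is met by a rotating coordinator: in round~$r$, node~$r$ sends its value to all nodes, and they adopt it.
This costs $\Theta(nt)$ messages.
The second bound is met by an algorithm of Galil, Mayer, and Yung~\cite{GalilMY95}, which takes superlinear time.

The question is whether one resource has to be traded for the other.
Chlebus, Kowalski, and Olkowski~\cite{ChlebusKO23} obtained linear time and linear communication together for $t=\cO(\frac{n}{\log n})$, and they asked how close to~$n$ this range can be extended.
We show that there is no trade-off between rounds and messages for any $t<n$, even if not a single round may be lost.

The main result is an algorithm that solves consensus in exactly $t+1$ rounds with $\cO(n)$ messages, for every $t<n$ and inputs from any domain.
It is given in Section~\ref{sec:consensus}.
The count includes the messages of faulty nodes.
As in~\cite{GalilMY95}, some messages carry lists of names.
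Two other implementations of the same algorithm use short messages and also take $t+1$ rounds.
For binary inputs, one sends $\cO(n)$ bits whenever $t\le (1-\varepsilon)n$, and the other sends $\cO(n\log^2 n)$ bits for every $t<n$.
In Section~\ref{sec:early} we give a variant that decides by round $\min\{t+1,f+\cO(1)\}$, where $f$ is the actual number of crashes, and sends $\cO(n\log n)$ messages.
Table~\ref{tab:summary} compares these bounds with earlier ones.

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
range of $t$ & rounds & communication & reference\\
\hline\hline
$t<n$ & $t+1$ & $\cO(nt)$ bits & rotating coordinator\\
$t<n$ & $\cO(n)$ & $\cO(n+t\sqrt t)$ messages & \cite{DworkHW98}\\
$t<n$ & $\cO(n^{1+\varepsilon})$ & $\cO(n)$ messages & \cite{GalilMY95}\\
$t<n$ & $\cO(f+1)$ & $\cO(n\log^5 n)$ messages & \cite{ChlebusK06}\\
$t<n$ & $\cO(t)$ & $\cO(n\log^4 n)$ bits & \cite{ChlebusKS09}\\
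$t<n/5$ & $\cO(t+\log n)$ & $\cO(n+t\log t)$ bits & \cite{ChlebusKO23}\\
\hline
$t<n$ & $t+1$ & $\cO(n)$ messages & Theorem~\ref{thm:main}\\
$t\le(1-\varepsilon)n$ & $t+1$ & $\cO(n)$ bits & Theorem~\ref{thm:main}\\
$t<n$ & $t+1$ & $\cO(n\log^2 n)$ bits & Theorem~\ref{thm:main}\\
$t<n$ & $\min\{t+1,f+\cO(1)\}$ & $\cO(n\log n)$ messages & Theorem~\ref{thm:early}\\
\hline
\end{tabular}
\caption{\label{tab:summary}
Deterministic agreement with crashes.
Bounds on bits refer to binary inputs, and $\varepsilon>0$ is any constant.
The last row gives the time to decide; in that algorithm nodes halt after round $t+1$.}
\end{table}

The algorithm keeps the rotating coordinator, but a coordinator informs only a constant number of its successors.
This fixes the value for a few rounds.
A small group of nodes uses these rounds to inform more successors, which gives a larger group time to do the same, and so on.
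Each group works in the background, during rounds whose coordinators have already been informed.
So it does no harm that a group needs time linear in its size.
Two things remain to be done.
A group has to carry out its task with linear communication despite crashes; this is the subject of Sections~\ref{sec:jump}--\ref{sec:dispatch}.
Further, the groups of $\Theta(\log t)$ different sizes must not all become active.
We require a group to switch off the smaller groups in a nearby stretch of rounds before it activates a larger one.
A packing argument then bounds the total size of all active groups by~$\cO(t)$.

\paragraph{Previous work.}

Dwork, Halpern, and Waarts~\cite{DworkHW98} reduced agreement to performing work with crash-prone nodes, and asked whether messages and time can be optimized together for the latter problem.
They obtained $\cO(n+t\sqrt t)$ messages in $\cO(n)$ rounds.
Galil, Mayer, and Yung~\cite{GalilMY95} reached $\cO(n)$ messages in $\cO(n^{1+\varepsilon})$ rounds, and $\cO(n)$ bits in exponential time.
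Algorithms that communicate over expanders brought both measures within polylogarithmic factors of the optimum~\cite{ChlebusK06,ChlebusKS09}, and within constant factors for $t=\cO(\frac{n}{\log n})$~\cite{ChlebusKO23}.
None of these algorithms is guaranteed to finish in $t+1$ rounds.

For exactly $t+1$ rounds, we know of no earlier worst-case bound below $\cO(nt)$ messages.
The recent round-optimal algorithms of Meir, Mirault, Peleg, and Robinson~\cite{MeirMPR25}, which are designed to save energy, send $\cO(nt)$ messages for binary inputs and $\cO(t^3+nt)$ in general.
Dolev and Lenzen~\cite{DolevL13} proved that deciding by round $f+1$ costs $\Omega(n^2f)$ messages.
Our results show that this cost disappears if the target is either $t+1$ or $f+\cO(1)$.

\paragraph{Related work.}

Several ingredients of our construction are known.
Treating the sending of a message as a unit of work, and taking over at a deadline determined by one's name, come from~\cite{DworkHW98}.
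Agreeing on a list of operational nodes and reorganizing a recursive computation around it was done in~\cite{DePriscoMY94,GalilMY95}.
Pointer jumping is a standard parallel technique~\cite{Wyllie79}.
Storing a value everywhere before confirming it is the principle of nonblocking commit~\cite{Skeen81}.
Descending to a half with few faults is the argument behind the recursive algorithms of~\cite{BermanGP92,CoanW92}.
Our protected intervals resemble leases~\cite{GrayC89}.

For Byzantine faults, Garay and Moses~\cite{GarayM98} combined $t+1$ rounds with optimal resilience and polynomial communication.
In that model $\Omega(t^2)$ messages are necessary~\cite{DolevR85}.
Randomized consensus with crashes and little communication was studied in~\cite{GilbertK10,HajiaghayiKO22}.

\paragraph{General perspective.}

The model and its classical results are presented by Lynch~\cite{Lynch96}.
The book by Georgiou and Shvartsman~\cite{GeorgiouS08} covers performing work in the presence of failures.

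\section{Technical Preliminaries}
\label{sec:preliminaries}

The nodes have names $1,\ldots,n$, know $n$ and~$t$, and start in the same round.
In a round, a node sends messages to any nodes, possibly including itself, then receives the messages sent to it in that round, and then computes.
A recipient knows the name of the sender.

If a node crashes in a round, an arbitrary subset of its messages for that round is delivered, and the node does nothing afterwards.
A node is \emph{operational} until it crashes.
It \emph{survives} a period of time if it is operational at the end of that period.
It is \emph{faulty} if it crashes during the execution.
We count every message that an operational node is instructed to send, including those in the round of its crash.
Intervals such as $(a,b]$ are sets of integers.

\paragraph{Algorithmic problems.}

In \emph{consensus}, every node has an input and every non-faulty node must decide.
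Each decision must be the input of some node.
All decisions must be equal, including those made by nodes that crash later.
In \emph{checkpointing}, the nodes decide on a common set of names.
This set must contain all non-faulty nodes and no node that crashed before sending a message.

\paragraph{Jobs.}

A \emph{job of length~$w$} is a sequential program of $w\ge1$ steps that acts on a \emph{state}.
A step takes two rounds.
The node that performs it sends \emph{requests} determined by the state, the recipients may reply, and the node computes the next state.
A state reached after $w$ steps is \emph{final}.
States can be passed between nodes, and a step may be performed many times.
Every state arises from an initial state by a sequence of steps, each performed by a node that survived that step.
So whenever a step begins, the requests of all earlier steps have reached their operational recipients.

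Our procedures are called on a list of nodes, the \emph{members}, which we identify with their ranks in the list.
An arbitrary subset of the members are \emph{participants}.
They know the list and begin in the same round, and the other members take no part in running the procedure.
A \emph{survivor} is a participant that survives the call.
Messages other than the requests and replies of the job are \emph{control messages}.
Every call is padded with idle rounds to its stated duration.

\section{Pointer Jumping}
\label{sec:jump}

Procedure \textsc{Jump}, given in Figure~\ref{fig:jump}, completes a job if sufficiently many members survive.
The $m$ members occupy the positions $1,\ldots,m$ of a line, and the steps occupy the positions $0,-1,\ldots,1-w$.
Each member moves a pointer down the line, skipping what earlier members have already covered.
All participants have the same initial state.

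\begin{figure}[t]
\hrule\FF
\texttt{Procedure} \textsc{Jump}
\FF\hrule\FF

wait for the $j$-th turn; set $p:=j-1$ and take the initial state

\texttt{for} each of the $v$ two-round slots of the turn \texttt{do} one of the following:
\begin{enumerate}[nosep,leftmargin=3em]
\item[] \texttt{if} $p\ge1$ \texttt{then} query member $p$; adopt its record if it answers, and otherwise set $p:=p-1$
\item[] \texttt{if} $-w<p\le 0$ \texttt{then} perform step $1-p$ and set $p:=p-1$
\item[] \texttt{if} $p=-w$ \texttt{then} stay idle
\end{enumerate}

after the turn, answer every query with the record
\FF\hrule
\caption{\label{fig:jump}
The code of participant~$j$, for a job of length $w$ and a parameter~$v$.
A record consists of the pointer~$p$ and the state.}
\end{figure}

The procedure has $vm$ slots and takes $2vm$ rounds.
A slot costs either one step or at most two control messages.
Let $p_j$ denote the pointer of a participant~$j$ at the end of its turn.
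A participant is \emph{reliable} if it survives its turn and every query addressed to it is answered.
All survivors are reliable.

\begin{lemma}
\label{lem:jump}
If $S$ is a set of reliable participants and $v|S|\ge m+w$, then some node in~$S$ ends its turn with a final state.
All reliable participants that end their turns with a final state have the same state.
\end{lemma}

\begin{proof}
We show by induction on $j$ that if $j$ survives its turn and $p_j>-w$, then
\begin{equation}
\label{eq:jump}
j-p_j\ \ge\ v\,|S\cap(p_j,j]|+1\ .
\end{equation}
Each slot of $j$ moves the pointer from some $p$ to some $p'<p$, and these $v$ intervals $(p',p]$ partition $(p_j,j-1]$.
For each of them, either $p'=p-1$ and $p\notin S$, or $(p',p]=(p_i,i]$ for some $i<j$ with $p_i>-w$.
In both cases $p-p'\ge v|S\cap(p',p]|+1$.
Summing over the slots gives $j-1-p_j\ge v|S\cap(p_j,j-1]|+v$, which implies~\eqref{eq:jump}.

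Suppose that $p_j>-w$ for all $j\in S$.
Take the largest $j\in S$, then the largest element of~$S$ that is at most~$p_j$, and so on.
The resulting intervals $(p_j,j]$ are disjoint, cover~$S$, and lie in $(-w,m]$.
By~\eqref{eq:jump}, we obtain $v|S|<m+w$, which is a contradiction.

For the second statement, let $i$ be the first reliable participant with $p_i=-w$.
If the pointer of some $j>i$ moves below~$i$, then it does so by adopting the record of~$i$, or the record of some $j'\in(i,j)$ with $p_{j'}<i$.
By induction on~$j$, node $j$ ends its turn with the record of~$i$.
\end{proof}

A job is \emph{simple} if its state is just the number of steps performed.
A record is then a pointer of $\cO(\log(m+w))$ bits.
We can convey it with $\cO(1)$ bits, by encoding it in the name of an intermediary.

\begin{lemma}
\label{lem:bits}
Fix $0<\delta\le1$.
There is a procedure for simple jobs of length at most $4m$ that takes $\cO(m)$ rounds, performs $\cO(m)$ steps, and sends $\cO(m)$ control messages of $\cO(1)$ bits each.
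It reaches a final state if there are at least $\delta m$ survivors.
\end{lemma}

\begin{proof}
Let $v=\lceil 10/\delta\rceil$ and $d=\lceil 2(v+2)/\delta^2\rceil$.
We use a fixed function $h$ from $[1,m]\times[1,d]$ to $[0,m-1]$.
Run \textsc{Jump} with three-round slots, in which member~$i$ answers a query as follows.
For each $a\in[1,d]$, it sends the pair $(a,\lfloor p_i/m\rfloor)$ to its $a$-th \emph{relay}, which is the member
\[
1+\bigl((p_i+h(i,a))\bmod m\bigr)\ .
\]
A participating relay forwards the pair to the member whose turn it is.
That member knows $i$, the pair, and the name of the relay, so it can compute~$p_i$.
The bounds on cost are immediate, and it remains to choose~$h$.

A \emph{pattern} specifies, for each of the $vm$ slots, whether an answer arrives in it.
A pattern determines numbers $p_1,\ldots,p_m$ by the rules of Figure~\ref{fig:jump}, without reference to~$h$.
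In any execution, the pointers of the participants that survive their turns are those of some pattern.
Given a pattern and a set $S$ of at least $\delta m$ members, call $i$ \emph{blocked} if none of its relays is in~$S$.

Choose $h$ uniformly at random.
For a fixed pattern and a fixed~$S$, members are blocked independently, each with probability at most $e^{-\delta d}$.
Take a union bound over patterns, sets~$S$, and sets of at least $\delta m/2$ members.
The probability that some pattern and some $S$ have at least $\delta m/2$ blocked members is at most
\[
2^{vm}\cdot 2^m\cdot 2^m\cdot e^{-\delta^2dm/2}<1\ .
\]
Fix an $h$ for which this does not happen.
If there are at least $\delta m$ survivors, take them as~$S$.
At least $\delta m/2$ of them are not blocked, and these are reliable.
Since $v\delta m/2\ge 5m$, Lemma~\ref{lem:jump} applies.
\end{proof}

\section{Jobs with Many Crashes}
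\label{sec:grow}

We now complete a job in linear time and with linearly many messages, even if only one participant survives.
We use two mutually recursive procedures.
Procedure \textsc{Grow}, given in Figure~\ref{fig:grow}, executes a job by a committee whose membership changes.
Procedure \textsc{Census}, given in Figure~\ref{fig:census}, lets the committee agree on who is left.
The constants are
\[
\lambda=360,\quad A=34\lambda^2,\quad E=8+2A,\quad \alpha=\lambda^4,\quad \beta=30(8+2\alpha),\quad \kappa=2(960\lambda+2\beta)\ .
\]

\begin{figure}[t]
\hrule\FF
\texttt{Procedure} \textsc{Grow}
\FF\hrule\FF
\begin{description}[nosep,leftmargin=2em]
\item[\sf Start:]
a participant $s$ that has not joined a committee by the end of round $6E(s-1)$ starts a lineage, with $Q=\{s\}$, $a=s$, and its own initial state
\item[\sf Session:]
let $m=|Q|$ and $a'=\min\{a+m,k+w\}$, and let $N$ be the set of members in $(a,a']$
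\begin{enumerate}[nosep]
\item $Q$ runs \textsc{Jump} with $v=4$ on the items in $(a,a']$
\item the nodes of $Q$ and the invited participants in $N$ run \textsc{Census} on the list $Q\cup N$; the input of a node is its final state from \textsc{Jump}, or \texttt{nil} if it has none
\item \texttt{if} the resulting table contains a state \texttt{then} the session \emph{succeeds}: adopt this state, set $a:=a'$, and let $Q$ be the set of names in the table

\texttt{else} remove from $Q$ the names that are not in the table
\item \texttt{if} $a=k+w$ \texttt{then} output the state \texttt{else} $Q$ begins the next session
\end{enumerate}
\end{description}
\FF\hrule
\caption{\label{fig:grow}
The procedure for $k$ members and a job of length $w\le 4k$.
A session lasts $Em$ rounds.}
\end{figure}

\begin{figure}[t]
\hrule\FF
\texttt{Procedure} \textsc{Census}
\FF\hrule\FF

\texttt{if} $m\le\lambda^2$ \texttt{then} send all known pairs to all members in each of $m$ rounds, output them, and return
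\begin{description}[nosep,leftmargin=2em]
\item[\sf Part~1: Collecting:]
run \textsc{Jump} with $v=4\lambda^2$ on the job that asks the members, one per step, for their inputs; the table in a final state is a \emph{candidate}
\item[\sf Part~2: Confirming:]
run \textsc{Jump} with $v=4\lambda^2$ on this job of $3m$ steps: ask each member for its candidate; if one was found, \emph{store} it at each member, and then \emph{confirm} each member
\item[\sf Part~3: Compacting:]
split the list into $\lambda$ nearly equal segments; in parallel, the unconfirmed participants of each segment run \textsc{Grow} on that segment, with the job that asks all $m$ members for their inputs and whether they are confirmed

let $C_i$ be the members of segment $i$ that its final state reports as unconfirmed

a node that has no stored table stores the table from this final state
\item[\sf Part~4: Overwriting:]
\texttt{for} $i=1$ \texttt{to} $\lambda$, in $30E\lfloor m/\lambda^2\rfloor$ rounds each: the nodes of $C_i$ run \textsc{Grow} on~$C_i$, with the job that stores one table at all $m$ members; this is the table stored at the starter of the lineage when it starts
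\item[\sf Output:] the table stored last
\end{description}
\FF\hrule
\caption{\label{fig:census}
The procedure for $m$ members.
All participants respond to the requests of these jobs throughout.}
\end{figure}

Procedure \textsc{Grow} works through $k+w$ \emph{items}, where $k$ is the number of members.
Item $y\le k$ sends member~$y$ an \emph{invitation}, which contains the parameters and the starting round of the current session.
Item $k+i$ is step~$i$ of the job.
A \emph{lineage} is a sequence of sessions.
Each session has a \emph{committee}~$Q$, a \emph{position}~$a$, and a state of the job; its \emph{size} is~$|Q|$.
An invited node joins the committee only if the session succeeds, and otherwise it goes back to waiting.
A lineage ends when it reaches position $k+w$, or when its next committee has no operational node.

In \textsc{Census}, every participant has an input.
A \emph{table} is a set of pairs, each consisting of a participant and its input.
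When \textsc{Census} calls \textsc{Grow} on $k$ members, it divides the $m$ requests into $k$ steps of at most $\lceil m/k\rceil$ requests each.

We prove the next two lemmas by a joint induction on the length of the list.
Lemma~\ref{lem:census} uses Lemma~\ref{lem:grow} for strictly shorter lists, and Lemma~\ref{lem:grow} uses Lemma~\ref{lem:census} for lists that are not longer.

\begin{lemma}
\label{lem:census}
Procedure \textsc{Census} on $m$ members takes $Am$ rounds.
All survivors output the same table, and it contains every survivor.
At most $(\alpha+\kappa)m$ messages are sent, and at most $\alpha m$ if there are at least $m/4$ survivors.
\end{lemma}

\begin{lemma}
\label{lem:grow}
Procedure \textsc{Grow} on $k$ members, of which $p$ participate, takes $30Ek$ rounds.
It performs at most $120k$ steps and sends at most $\beta k+8\kappa p$ control messages.
Lineages do not overlap in time.
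If there is a survivor, then the last lineage reaches a final state, and every survivor outputs this state.
\end{lemma}

\noindent\textbf{Proof of Lemma~\ref{lem:census}:}
Let $m\le\lambda^2$.
If there is a survivor, then no participant crashes in at least one of the $m$ rounds, and after that round all tables are equal.
The cost is at most $m^3\le\alpha m$.
From now on, let $m>\lambda^2$.

Suppose that a set $S$ of at least $m/\lambda^2$ participants survives Part~2.
Then $v|S|\ge4m$.
By Lemma~\ref{lem:jump}, a node of $S$ holds a candidate throughout Part~2.
By the same lemma, the job of Part~2 reaches a final state.
It finds a candidate on the way, so every operational participant gets confirmed.
Therefore Parts~3 and~4 have participants only if fewer than $m/\lambda^2$ participants survive Part~2.
In particular, $|C_i|<m/\lambda^2$, and the calls in Part~4 fit in their allotted rounds.

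Every stored table results from asking all the members, so it contains every survivor.
We show that the outputs are equal.
By Lemma~\ref{lem:jump}, all candidates held after Part~1 are the same table~$X$.
If some confirmation is sent, then all operational participants have already stored~$X$, and no other table is ever stored.
If no confirmation is sent, consider a survivor and its segment~$i$.
It belongs to $C_i$ and survives the $i$-th call of Part~4.
By Lemma~\ref{lem:grow}, the last lineage of this call stores one table at all operational participants, after the other lineages have ended.
Later calls can store only that table.

A segment has at most $2m/\lambda$ members, so the number of rounds is at most
\[
16\lambda^2m+60E\,\frac{m}{\lambda}+30E\,\frac{m}{\lambda}=\Bigl(16\lambda^2+2+\frac{A}{2}\Bigr)m\le Am\ .
\]
Parts~1 and~2 send at most $16\lambda^2m\le\alpha m$ messages, and nothing else is sent if there are at least $m/4$ survivors.
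Parts~3 and~4 make at most $2\lambda$ calls of \textsc{Grow}.
A call on $k$ members causes at most $120k\cdot2\lceil m/k\rceil\le480m$ requests and replies.
Together these calls have at most $2m$ members and at most $2m/\lambda^2$ participants.
So they send at most $(960\lambda+2\beta+16\kappa/\lambda^2)\,m\le\kappa m$ messages.
\qed

\noindent\textbf{Proof of Lemma~\ref{lem:grow}:}
A session of size $m$ needs $8m$ rounds for \textsc{Jump} and at most $2Am$ rounds for \textsc{Census}, so it fits in $Em$ rounds.
By Lemmas~\ref{lem:jump} and~\ref{lem:census}, all nodes that survive it compute the same parameters for the next session.
No operational node is ever removed from a committee.

Call a session \emph{damaged} if more than half of its committee has crashed by its end.
If a session is not damaged, apply Lemma~\ref{lem:jump} to the nodes of the committee that survive it.
One of them has a final state, and this state appears in the table, so the session succeeds.
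Moreover, at least a quarter of $Q\cup N$ are survivors of its \textsc{Census}.

A node that crashes in a session may be in the committee of the next session, but of no later one.
So each node counts as crashed in at most two sessions.
It follows that the damaged sessions in any initial part of a lineage have total size at most four times the number of nodes that have been in its committees so far.

Consider a session at position $a$ of a lineage started by~$s$, and let $u=a-s+1$.
All committees so far lie in $[s,a]$.
The earlier successful sessions have total size at most~$u$, since each advanced the position by its size.
The earlier unsuccessful sessions are damaged, so they have total size at most~$4u$.
The current session has size at most~$u$.
Thus the total size is at most $6u$, and the session ends by round
\begin{equation}
\label{eq:deadline}
6E(s-1)+6Eu=6Ea\ .
\end{equation}

Suppose that all participants below $s$ have crashed when $s$ starts, as is the case for the first lineage.
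Then at every position~$a$, all operational participants in $[1,a]$ are in the committee, because a successful session invites all of~$N$.
A participant $y>a$ does not start until round $6E(y-1)\ge6Ea$ is over.
By~\eqref{eq:deadline}, no other lineage starts while this one is running.
If this lineage reaches position $k+w$, then every operational participant is in its committee and outputs its state.
Otherwise all participants up to its last position have crashed.
The next starter, if any, is then the lowest operational participant, and the argument repeats.

Different lineages have disjoint ranges $[s,a]$ of positions.
Hence all sessions have total size at most $6(k+w)\le30k$, and they end by round $30Ek$.
The damaged ones have total size at most~$4p$.
A session of size $m$ performs at most $4m$ steps.
It sends at most $(8+2\alpha)m$ control messages, and at most $2\kappa m$ more if it is damaged.
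Summing over the sessions completes the proof.
\qed

All inputs other than \texttt{nil} in one table are equal, so a table can be written as a set of names and one state.
The lists shrink geometrically along the recursion.
Thus a control message of \textsc{Grow}, including a label that identifies its call, consists of $\cO(k\log n)$ bits and at most one state of the outermost job.

\section{Dispatching Notices}
\label{sec:dispatch}

The consensus algorithm uses the preceding procedures through one interface.
A \emph{dispatch} has a \emph{length} $\ell=g2^j$, where $g$ is a constant and $j\ge0$.
It has a nonempty list of at most $4\ell$ members, called its \emph{pool}.
It also has four \emph{phases}, each of which is a possibly empty list of messages to be sent.
These messages are called \emph{notices}, and they need no replies.
A phase is \emph{completed} once each of its notices has been sent by a node that survived the round of sending.
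The dispatch is completed once all four phases are.

We implement dispatches in three \emph{modes}, called general, dense, and short.
The dense mode has a constant parameter $0<\delta\le1$.

\begin{proposition}
\label{pro:dispatch}
For each mode there is a constant $g$, divisible by $16$, such that a dispatch of length $\ell=g2^j$ takes at most $\ell/16$ rounds and has the following properties.
\begin{enumerate}[nosep,label=\rm(\alph*)]
\item Only participants send notices, and a notice is sent only after all earlier phases are completed.
\item In the general and short modes, the dispatch is completed if it has a survivor.
In the dense mode, it is completed if the survivors make up at least a $\delta$ fraction of the pool.
\item In the general and dense modes, there are $\cO(\ell)$ control messages, and a phase with $W$ notices causes $\cO(\ell+W)$ notices to be sent.
In the dense mode, a control message has $\cO(1)$ bits.
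In the short mode, the control messages have $\cO((j+1)^2\ell)$ bits in total, and a phase with $W$ notices causes $\cO((j+1)^2(\ell+W))$ notices to be sent.
\end{enumerate}
\end{proposition}

\begin{proof}
In the general and dense modes, split the pool into at most $4g$ parts of at most $2^j$ members each.
The parts work independently and in parallel.
A part with $m$ members cuts each phase of $W$ notices into $m$ steps of at most $\lceil W/m\rceil$ notices.
This gives a simple job of length~$4m$.
The part executes it by \textsc{Grow} in the general mode, and by the procedure of Lemma~\ref{lem:bits} in the dense mode.
This takes at most $K2^j$ rounds, for an integer $K$ independent of~$g$, and we set $g=16K$.
Property~(a) holds for every job.
Properties (b) and~(c) follow from Lemmas~\ref{lem:bits} and~\ref{lem:grow}, since in some part the fraction of survivors is at least as large as in the pool.

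In the short mode, split the pool into $\cO(j+1)$ parts of at most $\lfloor 2^j/(j+1)\rfloor$ members each.
A part with $m$ members appends a fifth phase, which \emph{releases} its members.
It makes $j+1$ passes, with \emph{strides} $B=1,2,4,\ldots,2^j$.
The participants of a pass are those not released before it.
In a pass, each phase is cut into $u=\lceil m/B\rceil$ nearly equal steps, and the part runs \textsc{Jump} with $v=7$ and the following slots.
If $p\ge1$, a node queries all members in $(p-B,p]$.
It adopts the pointer of the highest one that answers, or subtracts $B$ from $p$ if none does.
If $-5uB<p\le0$, it performs step $\lfloor -p/B\rfloor+1$ and subtracts $B$ from~$p$.
If $p\le-5uB$, it has finished.

Let $S$ be the set of survivors of a pass.
If a participant~$i$ survives its turn without finishing, then $i-p_i\ge B(6|S\cap(p_i,i]|+1)$.
This follows as~\eqref{eq:jump} did: by induction, each of the seven slots covers an interval $I$ of length at least $B(6|S\cap I|+1)$.
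All these intervals lie in $(-5uB,m]$, which has length at most $6uB$.
So, as in Lemma~\ref{lem:jump}, if $|S|\ge u$ then some node finishes and all operational participants are released.
The last pass has $u=1$, and no node is released before the four phases are completed.
This gives~(b), and (a) holds as before.

It also follows that the pass with stride $B$ has at most $2m/B$ participants.
They cause at most $28m$ queries and answers, of $\cO(j+1)$ bits each, and they perform at most $14u$ steps.
Summing over the passes and the parts gives~(c).
The passes take $14m(j+1)\le14\cdot2^j$ rounds, so $g=16\cdot14$ suffices.
\end{proof}

\section{Consensus in $t+1$ Rounds}
\label{sec:consensus}

The algorithm is called \textsc{Tight-Consensus} and is given in Figure~\ref{fig:consensus}.
All its dispatches use the same mode.

\subsection{The Algorithm}

Let $T=t+1$.
The nodes $1,\ldots,T$ are \emph{coordinators}, and coordinator~$r$ is associated with round~$r$.
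Let $L$ be the least number of the form $g2^j$ that is at least~$T$, where $j\ge0$.
A \emph{block} is an interval $I=(e-\ell,e]$ such that
\[
\ell\in\{g,2g,4g,\ldots,L\},\qquad 1\le e\le T,\qquad e\equiv T \pmod \ell\ .
\]
The block is \emph{final} if $e=T$, and then we denote it by~$F_\ell$.
Otherwise it is \emph{ordinary}, and then $e+\ell\le T$.
The blocks form a tree with root~$F_L$, in which the \emph{parent} of a block is the block of twice the length that contains it.
An ordinary block $I=(e-\ell,e]$ with $\ell\ge4g$ has a \emph{cover}
\[
J(I)=(e+\ell/4,\ e+\ell/2]\ ,
\]
which is also an ordinary block.

The pool of a block contains the coordinators that belong to the block.
In the general and short modes it contains nothing else.
We use the dense mode when $t\le(1-\varepsilon)n$, with $q=\lceil2/\varepsilon\rceil$ and $\delta=\frac{1}{2q}$.
In this mode, the pool also contains the node $T+r/q$ for each of its coordinators~$r$ that is divisible by~$q$.
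These nodes exist: if $T\ge q$, then $n-T\ge\varepsilon n-1\ge 2T/q-1\ge T/q$.

Every block other than $F_g$ has a dispatch, with the length and the pool of that block.
The dispatch is run at the beginning of a fixed interval of rounds, called the \emph{window} of the block.
The window is
\[
(e+\ell/16,\ e+\ell/8]\ \text{ for an ordinary block,}\qquad (T-3\ell/8,\ T-\ell/4]\ \text{ for $F_\ell$ with $\ell\ge 2g$.}
\]

Each node keeps a \emph{value}, which is initially its input.
Every notice carries the current value of its sender, and the recipient adopts that value.
A \emph{plain} notice has no other effect.
The other kinds of notices are \texttt{activate}$(I)$, \texttt{mute}$(I)$, and \texttt{finished}.

\begin{figure}[t]
\hrule\FF
\texttt{Algorithm} \textsc{Tight-Consensus}
\FF\hrule\FF
\begin{description}[nosep,leftmargin=2em]
\item[\sf Coordinator $r\le T-g$, in the block $I=(e-g,e\rbrack$:] \

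in round $r$, send a plain notice to the coordinators in $(r,e+g]$

in round $r+1$, send \texttt{activate}$(I)$ to the pool of $I$
\item[\sf Coordinator $r>T-g$:] in round $r$, send a plain notice to all nodes
\item[\sf Participation:] a node participates in the dispatch of $I$ if, before the window of~$I$, it has received \texttt{activate}$(I)$ and has not received \texttt{mute}$(J)$ for any $J\supsetneq I$
\item[\sf Phases of an ordinary block $I=(e-\ell,e\rbrack$:] \
\begin{enumerate}[nosep]
\item a plain notice to the coordinators in $(e,e+2\ell]$
\item \texttt{if} $\ell\ge4g$ \texttt{then} \texttt{activate}$(J(I))$ to the pool of $J(I)$
\item \texttt{if} $\ell\ge4g$ \texttt{then} \texttt{mute}$(J(I))$ to the pool of $J(I)$
\item \texttt{activate}$(P)$ to the pool of the parent $P$ of $I$
\end{enumerate}
\item[\sf Phases of a final block $F_\ell$, for $\ell\ge2g$:] \
\begin{enumerate}[nosep]
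\item a plain notice to the coordinators in $F_\ell$
\item \texttt{if} $\ell\ge4g$ \texttt{then} \texttt{activate}$(F_{\ell/2})$ to the pool of $F_{\ell/2}$
\item a plain notice to all nodes; a participant that has received \texttt{finished} omits these notices, but proceeds as if it had sent them
\item \texttt{finished} to the pool of $F_\ell$
\end{enumerate}
\item[\sf Decide:] on the current value, at the end of round $T$
\end{description}
\FF\hrule
\caption{\label{fig:consensus}
The algorithm for $T=t+1$.
A node carries out all its roles concurrently.}
\end{figure}

\begin{lemma}
\label{lem:windows}
The windows have the following properties.
\begin{enumerate}[nosep,label=\rm(\alph*)]
\item If the phases of $I=(e-\ell,e]$ include \texttt{activate}$(I')$, then the window of $I'$ begins after the window of $I$ ends, and it ends by round $\min\{T,e+2\ell\}$.
\item The window of a block contained in $J(I)$ begins after the window of $I$ ends.
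\item Distinct nested ordinary blocks have disjoint windows.
Distinct final blocks have disjoint windows, and the window of the longer block comes first.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be ordinary, so that its window ends in round $e+\ell/8$.
The windows of $J(I)$ and of the blocks inside it lie in $(e+\ell/4,e+\ell]$, and $e+\ell\le T$.
An ordinary parent ends at some $e'\in\{e,e+\ell\}$ with $e'+2\ell\le T$, and its window is $(e'+\ell/8,e'+\ell/4]$.
A final parent occurs only for $e=T-\ell$, and its window is $(e+\ell/4,e+\ell/2]$.
Lastly, the window of $F_{\ell/2}$ is $(T-3\ell/16,T-\ell/8]$, which comes after that of~$F_\ell$.
\end{proof}

A coordinator $r$ in an ordinary block $(e-g,e]$ activates it in round $r+1\le e+g/16$.
Together with Lemma~\ref{lem:windows}, this shows that every notice \texttt{activate}$(I)$ is sent before the window of~$I$.

\subsection{Correctness}

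Call a coordinator $r$ \emph{present} if it is operational at the start of round~$r$.
For a round~$\tau$, let $r\le\tau$ be the last present coordinator, and let $x(\tau)$ be its value at the start of round~$r$.
No notice is sent before the round of the first present coordinator, so $x$ is defined wherever we use it.

An interval of rounds $[\rho,\tau]\subseteq[1,T]$ is \emph{protected} if coordinator $\rho$ is present, and every present coordinator $y\in(\rho,\tau]$ receives a notice in some round of $[\rho,y-1]$.

\begin{lemma}
\label{lem:protected}
If \texttt{activate}$(I')$ is sent in round~$\sigma$, then some protected interval contains both $\sigma$ and the window of~$I'$.
\end{lemma}

\begin{proof}
We use induction on~$\sigma$.
Suppose first that the sender acts as coordinator $r=\sigma-1$, so that $I'=(e-g,e]$.
It survived round~$r$, so $[r,e+g]$ is protected, and this interval is as required.

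Otherwise the sender participates in the dispatch of some block $I=(e-\ell,e]$.
It received \texttt{activate}$(I)$ earlier.
By induction, the window of~$I$ lies in a protected interval $[\rho,\tau]$.
Phase~1 of~$I$ has been completed, by Proposition~\ref{pro:dispatch}(a).
Let $\tau'=\min\{T,e+2\ell\}$.
Every present coordinator in $(\tau,\tau']$ is a recipient in that phase, and so has received a notice during the window of~$I$.
Hence $[\rho,\max\{\tau,\tau'\}]$ is protected.
It contains the window of~$I'$, by Lemma~\ref{lem:windows}(a).
\end{proof}

\begin{lemma}
\label{lem:value}
Every notice sent in round $\tau$ carries the value $x(\tau)$.
The function $x$ is constant on every protected interval $[\rho,\tau]$.
\end{lemma}

\begin{proof}
We prove both statements by induction on~$\tau$.
Let $[\rho,\tau]$ be protected, and let $y\in(\rho,\tau]$.
If $y$ is not present, then $x(y)=x(y-1)$.
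If $y$ is present, then the last notice it received before round~$y$ came in some round $\sigma\in[\rho,y-1]$, and so $x(y)=x(\sigma)$.
Therefore $x$ is constant on $[\rho,\tau]$.

Consider a notice sent in round~$\tau$.
If the sender is coordinator~$\tau$, then it carries $x(\tau)$ by definition.
Otherwise there is a protected interval $[\rho,\tau]$ such that the sender either is coordinator $\rho=\tau-1$, or has received an \texttt{activate} notice in a round of $[\rho,\tau-1]$.
This follows from Lemma~\ref{lem:protected} and its proof, since an initial part of a protected interval is protected.
In both cases the value of the sender is $x(\sigma)$ for some $\sigma\in[\rho,\tau-1]$, and this equals~$x(\tau)$.
\end{proof}

A block is \emph{healthy} if the number of faulty nodes in its pool is smaller than the number of coordinators in its pool.

\begin{lemma}
\label{lem:healthy}
There is a non-faulty coordinator $r^*$ such that all blocks containing $r^*$ are healthy.
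The dispatch of a healthy block is completed if all non-faulty nodes of its pool participate.
\end{lemma}

\begin{proof}
The root is healthy, because its pool has $t+1$ coordinators.
The pools of the children of a block partition its pool, so a healthy block of length greater than $g$ has a healthy child.
Descend in this way to a healthy block of length~$g$, and let $r^*$ be a non-faulty coordinator in it.

A healthy block has a non-faulty node in its pool.
In the dense mode, a pool with $z$ coordinators has between $z+\lfloor z/q\rfloor$ and $2z$ nodes.
If the block is healthy, then at least $\lfloor z/q\rfloor+1>2\delta z$ of these nodes are non-faulty.
So Proposition~\ref{pro:dispatch}(b) applies in every mode.
\end{proof}

\begin{lemma}
\label{lem:climb}
If $r^*\le T-g$, then the dispatch of the shortest final block containing $r^*$ is completed.
\end{lemma}

\begin{proof}
Let $I_0\subset I_1\subset\cdots\subset I_k$ be the blocks that contain~$r^*$, up to the shortest final one.
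Call a block \emph{fully activated} if all non-faulty nodes in its pool receive an \texttt{activate} notice for it.
Coordinator $r^*$ fully activates~$I_0$.
Let $i\le k$ be the largest index such that $I_i$ is fully activated.

A notice \texttt{mute}$(J)$ is sent only if $J$ is ordinary and fully activated, by Proposition~\ref{pro:dispatch}(a).
By the choice of~$i$, no such notice is ever sent for a block $J\supsetneq I_i$.
So all non-faulty nodes in the pool of $I_i$ participate in its dispatch, which is completed by Lemma~\ref{lem:healthy}.
If $i<k$, then this dispatch fully activates $I_{i+1}$, which is a contradiction.
\end{proof}

\begin{lemma}
\label{lem:agreement}
Every node that survives round $T$ decides on $x(T)$, and $x(T)$ is the input of a present coordinator.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:value}, it suffices for the first statement to find a protected interval $[\rho,T]$ during which every such node receives a notice.
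If $r^*>T-g$, then $[r^*,T]$ is such an interval.

Otherwise a notice \texttt{finished} is sent, by Lemma~\ref{lem:climb}.
Consider the first one, and let $F_\ell$ be the block whose dispatch sends it.
No notices were omitted before that moment, so Phase~3 of $F_\ell$ has reached all operational nodes.
By Lemma~\ref{lem:protected}, the window of $F_\ell$ lies in a protected interval $[\rho,\tau]$.
Then $[\rho,T]$ is protected as well, and it is as required.

Finally, if $r$ is present, then $x(r)$ is either the input of~$r$ or, by Lemma~\ref{lem:value}, equal to $x(\sigma)$ for some $\sigma<r$.
The second statement follows by induction.
\end{proof}

\subsection{Communication}

A block is \emph{executed} if its dispatch has a participant.
The other blocks cost nothing.
The ordinary blocks have total length $\Theta(T\log T)$, but muting keeps the executed ones within linear total length.

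\begin{lemma}
\label{lem:packing}
The executed ordinary blocks have total length at most $50L$.
\end{lemma}

\begin{proof}
Let $X$ be this total length.
Call an ordinary block \emph{promoting} if a notice of its Phase~4 is sent, and let $Y$ be the total length of the promoting blocks.
An executed ordinary block has been activated.
So it has length~$g$, or it is the cover of an executed ordinary block, or it is the parent of a promoting block.
Therefore
\[
X\le L+X/4+2Y\ .
\]
It suffices to show that $Y\le18L$.
The blocks of lengths $g$ and $2g$ contribute at most~$2L$.

If $I$ is a promoting block of length at least~$4g$, call $J(I)$ a \emph{hole}.
Phase~3 of $I$ is completed within the window of~$I$.
By Lemma~\ref{lem:windows}(b), no block properly contained in a hole is executed.

Fix a hole $H=(a,a+s]$ that is maximal under inclusion.
Let $I=(e-\ell,e]$ be a promoting block with $J(I)\subseteq H$.
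Then $\ell\le4s$ and $a\le e+\ell/4$.
The block $I$ is not properly contained in~$H$, because it is executed.
It is not equal to~$H$, because it is disjoint from~$J(I)$.
Since $I$ ends before $H$ does, it must begin before~$H$, that is, $e-\ell<a$.
Thus $a-\ell/4\le e<a+\ell$, which leaves at most two choices of $I$ for each length~$\ell$.

It follows that the promoting blocks whose covers lie in $H$ have total length at most $2(4s+2s+s+\cdots)=16s$.
The maximal holes are disjoint and have total length at most~$L$.
Hence $Y\le2L+16L$.
\end{proof}

\begin{lemma}
\label{lem:broadcast}
At most two dispatches of final blocks send any notice of Phase~3.
\end{lemma}

\begin{proof}
Let $F_\ell$ be the longest final block whose dispatch sends such a notice.
We may assume $\ell\ge4g$, as otherwise no final dispatch follows.
Phase~2 of $F_\ell$ is completed, so $F_{\ell/2}$ is fully activated.
If $r^*\in F_{\ell/2}$, then $F_{\ell/2}$ is healthy.
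Its dispatch is then completed, since no \texttt{mute} notice affects a final block.
If $r^*\notin F_{\ell/2}$, then the dispatch of some final block of length at least $\ell$ is completed, by Lemma~\ref{lem:climb}.
In both cases, all operational nodes in the pool of $F_{\ell/2}$ have received \texttt{finished} by the end of its window.
The dispatches of shorter final blocks come later and use only these nodes, so they omit Phase~3.
\end{proof}

\begin{theorem}
\label{thm:main}
Algorithm \textsc{Tight-Consensus} solves consensus with up to $t$ crashes in exactly $t+1$ rounds.
For inputs of $b\ge1$ bits, it sends
\begin{enumerate}[nosep,label=\rm(\alph*)]
\item $\cO(n)$ messages, for every $t<n$, in the general mode;
\item $\cO(n)$ messages and $\cO(nb)$ bits, for $t\le(1-\varepsilon)n$ and any fixed $\varepsilon>0$, in the dense mode;
\item $\cO(nb\log^2(t+2))$ bits, for every $t<n$, in the short mode.
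\end{enumerate}
\end{theorem}

\begin{proof}
Correctness is given by Lemma~\ref{lem:agreement}.
The rules for coordinators send $\cO(gT)+gn=\cO(n)$ notices.
The executed blocks, ordinary and final, have total length at most $52L=\cO(T)$, by Lemma~\ref{lem:packing}.
A phase of a block of length $\ell$ has $\cO(\ell)$ notices, except for Phase~3 of a final block, which has~$n$.
By Lemma~\ref{lem:broadcast}, at most two of these exceptional phases send anything.
Proposition~\ref{pro:dispatch}(c) now gives $\cO(n)$ messages in the general and dense modes.
In the short mode, it gives $\cO(n\log^2(t+2))$ notices and control bits.

It remains to check that no message has to name a block.
By Lemma~\ref{lem:windows}(c), in any round a node belongs to at most one ordinary dispatch and at most one final dispatch.
So the sender, the round, and a tag of $\cO(1)$ bits determine the rule or the dispatch that a message comes from, and also the phase of a notice.
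Thus a notice needs only $b+\cO(1)$ bits.
\end{proof}

\begin{corollary}
For any fixed $\eta>0$ and every $t<n$, checkpointing can be solved in $(1+\eta)t+\cO(1)$ rounds with $\cO(n)$ messages.
\end{corollary}

\begin{proof}
Split the coordinators into $\cO(1)$ lists of at most $\lceil\eta T/(30E)\rceil$ members each.
In parallel, each list of $k$ members runs \textsc{Grow} on the job that asks all nodes for their names, $\lceil n/k\rceil$ nodes per step.
By Lemma~\ref{lem:grow}, this takes $\eta T+\cO(1)$ rounds and $\cO(n)$ messages.
Every surviving coordinator obtains a set that contains all non-faulty nodes and only nodes that replied.
Run \textsc{Tight-Consensus} with these sets as the inputs of the coordinators, and with arbitrary inputs elsewhere.
By Lemma~\ref{lem:agreement}, the decision is one of these sets.
\end{proof}

\section{Early Deciding}
\label{sec:early}

Algorithm \textsc{Early-Consensus} is a modification of \textsc{Tight-Consensus} in the general mode.
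For each block length~$\ell$, let the \emph{reserve} $Z_\ell$ consist of the $\min\{n,4\ell\}$ nodes with the highest names.
Each ordinary block $I=(e-\ell,e]$ gets a second dispatch of length~$\ell$, called its \emph{reserve dispatch}.
It has the pool~$Z_\ell$, the window $(e+\ell/4,e+\ell/2]$, and the following phases:
\begin{enumerate}[nosep]
\item a plain notice to the coordinators in $(e,e+2\ell]$;
\item if the block $(e,e+\ell]$ is ordinary, a notice to $Z_\ell$ that activates its reserve dispatch;
\item a plain notice to all nodes;
\item a notice \texttt{decide} to all nodes.
\end{enumerate}
An activated node participates, unless it was a survivor of an earlier reserve dispatch of the same length.
In the original dispatch of~$I$, Phase~2 now activates the reserve dispatch of $I$ at the nodes of~$Z_\ell$, and Phase~3 is empty.
So covers and muting are not used.
A node decides on the value in the first \texttt{decide} notice it receives, and otherwise it decides at the end of round~$T$.
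It follows the algorithm until round~$T$ in either case.

\begin{theorem}
\label{thm:early}
For every $t<n$, algorithm \textsc{Early-Consensus} solves consensus with $\cO(n\log(t+2))$ messages.
If $f\le t$ nodes crash, then all non-faulty nodes decide by round $\min\{t+1,f+2g\}$, where $g$ is an absolute constant.
\end{theorem}

\begin{proof}
The new activations satisfy Lemma~\ref{lem:windows}(a), and a reserve dispatch has the same Phase~1 as an ordinary one.
So the proofs of Lemmas~\ref{lem:protected}--\ref{lem:agreement} and~\ref{lem:broadcast} apply unchanged.
Suppose that a notice \texttt{decide} is sent in round~$\tau$.
The window of its dispatch lies in a protected interval, and Phase~3 has reached all operational nodes.
So this interval extends to~$T$, and the notice carries $x(\tau)=x(T)$.
This gives correctness.

We count the messages for each length~$\ell$ separately.
Apart from Phases~3 and~4 of reserve dispatches, the dispatches of ordinary blocks of length $\ell$ send $\cO(L)$ messages in total.
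Consider the first reserve dispatch of length $\ell$ that sends a notice of Phase~3.
If there is a next one, then all operational nodes of $Z_\ell$ have been activated for it.
After that next dispatch, each of them has either crashed or been a survivor of a reserve dispatch of length~$\ell$, and so never participates in one again.
Hence at most two reserve dispatches of length $\ell$ reach Phase~3, and each length costs $\cO(n)$ messages.
There are $\cO(\log(t+2))$ lengths.
Coordinators and final blocks send $\cO(n)$ messages, as before.

For the time bound, let $r$ be the lowest non-faulty node, so that $r\le f+1$.
Let $\ell$ be the least length such that $Z_\ell$ contains a non-faulty node; it exists because $|Z_L|\ge T$.
If $\ell>g$, then $Z_{\ell/2}$ consists of $2\ell$ faulty nodes, all higher than~$r$, and so $f\ge r-1+2\ell$.
Whether or not $\ell>g$, we obtain $r-1+2\ell\le f+2g$.

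Let $I=(e-\ell,e]$ be the block of length $\ell$ that contains~$r$, so that $e\le r-1+\ell$.
If $I$ is final, then $T=e\le f+2g$.
Otherwise, since nothing is muted, node $r$ is a survivor of the dispatches of all ordinary blocks that contain it, by induction on their length.
The dispatch of $I$ therefore activates a non-faulty node of~$Z_\ell$.
This node is a survivor of the reserve dispatch of~$I$, or of an earlier one.
That dispatch is completed, so all non-faulty nodes decide by round $e+\ell/2\le f+2g$.
\end{proof}

\section{Discussion}

For every $t\le n-2$, the optimal number of rounds and the optimal order of messages for consensus with crashes can be attained by one deterministic algorithm.
For binary inputs the same holds for bits, as long as a constant fraction of the nodes is guaranteed to be non-faulty.
The constants are large, and we made no attempt to reduce them.
The general and short modes are explicit, while the dense mode uses the function $h$ of Lemma~\ref{lem:bits}, whose existence is proved probabilistically.

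We do not know whether $\cO(n)$ bits and linear time can be combined when $n-t=o(n)$.
Section~\ref{sec:consensus} uses dispatches only through Proposition~\ref{pro:dispatch}.
So a procedure that completes simple jobs with a single survivor, using linearly many rounds, steps, and control bits, would give $\cO(n)$ bits in exactly $t+1$ rounds.

Two questions remain about early deciding.
One is whether the logarithmic factor in Theorem~\ref{thm:early} can be removed.
The other is to find the least constant $c$ for which deciding by round $f+c$ is possible with nearly linear communication.
The lower bound of~\cite{DolevL13} shows that $c\ge2$.

\end{document}
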